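\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{intthm}{Theorem}
\renewcommand{\theintthm}{\Alph{intthm}}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\mbP}{\mathbb{P}}
\newcommand{\mbF}{\mathbb{F}}
\newcommand{\mcX}{\mathcal{X}}
\newcommand{\mcY}{\mathcal{Y}}
\newcommand{\mcN}{\mathcal{N}}
\newcommand{\mcM}{\mathcal{M}}
\newcommand{\mr}{\mathrm}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Hf}{H^{\mr{full}}}

\begin{document}

\title[The number of tame covers in positive characteristic]{An asymptotic formula \\ for the number of tame covers \\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In characteristic $p$, the number of covers of a curve with prescribed tame ramification depends on the position of the branch points, and Frobenius' character formula does not compute it. For odd $p$, we determine this number asymptotically as more and more generic simple branch points are added. The formula holds over the projective line and over the generic elliptic curve, in every degree, for arbitrary tame ramification at arbitrarily placed points, and its relative error is exponentially small. As a consequence, we obtain an inequality for covers with no auxiliary branch points, which is a non-abelian analogue of the bound of the $p$-rank by the genus.
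\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $X$ be a proper smooth connected curve of genus $g$ over an algebraically closed field of odd characteristic $p$, and let $x_1,\dots,x_r$ be distinct points of $X$. Let $C_1,\dots,C_r$ be conjugacy classes in the symmetric group $S_n$ ($n\geq2$) which are \emph{$p$-regular}, i.e., consist of elements of order prime to $p$. We write
\[ H_b(X;C_1,\dots,C_r) \]
for the number of degree $n$ covers of $X$ which have local monodromy $C_i$ at $x_i$, are simply branched at $b$ further generic points, and are \'etale elsewhere. Each cover is weighted by the inverse of the order of its automorphism group. By the Riemann--Hurwitz formula, this number vanishes unless
\begin{equation}\tag{$*$}
(-1)^b=\sgn(C_1)\cdots\sgn(C_r).
\end{equation}

Consider the graph $\Gamma$ whose vertices are the $p$-regular elements of $S_n$, two of them being adjacent when they differ by a transposition. Let $\theta$ be the largest eigenvalue of its adjacency matrix, and let $e$ be the corresponding eigenfunction, normalized by $e(1)=1$. It is a positive class function (cf.\ \S\,2). Put
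\[ w(C):=\sum_{\sigma\in C}e(\sigma),\qquad N:=\sum_{\sigma\in\Gamma}e(\sigma)^2. \]
Our main result is the following.

\begin{intthm}[= Theorem \ref{main}]
Suppose that $X$ is the projective line, or an elliptic curve whose $j$-invariant is transcendental over $\mbF_p$. Then, for $b$ satisfying $(*)$,
\[ H_b(X;C_1,\dots,C_r)=2\,(n!\,N)^{g-1}\cdot\theta^{\,b}\cdot\prod_{i=1}^r w(C_i)\cdot\bigl(1+O(\rho^b)\bigr). \]
Here $\rho<1$ depends only on $(n,p)$, and the implied constant only on $(n,p,r)$. The same formula holds for the number of covers with monodromy group $S_n$.
\end{intthm}

No relation between $n$ and $p$ is assumed, and the points $x_i$ need not be general.

Over the complex numbers, the Riemann existence theorem identifies covers with tuples of permutations, and Frobenius' formula counts these tuples. By Grothendieck's specialization theorem (cf.\ \cite{SGA1}, Exp.\,XIII), the count is unchanged in characteristic $p>n$. In that case $e=1$, $N=n!$ and $\theta=\binom n2$, so Theorem A gives the leading term of Frobenius' formula. For $p\leq n$ the situation is different. A family of tame covers can become inseparable even when the branch points stay apart, so the number of covers varies with their position. Indeed, over $\overline{\mbF}_p$ the tame fundamental group determines a hyperbolic curve up to finitely many possibilities (cf.\ \cite{T}).

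On the other hand, some counting problems peculiar to characteristic $p$ have closed answers. Y.~Wakabayashi \cite{Wa} proved a formula, conjectured by K.~Joshi, for the number of dormant indigenous bundles on a general curve. These bundles are related to covers, since a separable map $Y\to\mbP^1$ defines a branched projective structure on $Y$ with vanishing $p$-curvature. This suggests the following question.
\begin{quote}
\textit{What replaces Frobenius' formula for the number of tame covers in characteristic $p$?}
\end{quote}

For $p\leq n$, the published answers that we know of concern special types of covers. B.~Osserman \cite{O1}, \cite{O2} counted three-point covers of genus $0$ with a single ramification point in each branched fiber. M.~Raynaud \cite{R} and S.~Wewers \cite{We2} analysed the reduction of three-point Galois covers when $p^2$ does not divide the order of the group. Building on this work, I.~Bouw and Osserman \cite{BO} computed the numbers of certain three- and four-point covers of degree $p$ and genus $0$; see also \cite{BZ}. M.~Hippold \cite{Hi} has recently studied logarithmic Hurwitz spaces with wild ramification.

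The basic obstacle is that degenerating the base curve gives only a \emph{lower bound} for the number of covers. Bouw \cite{B} showed that covers really can be lost in this process, even when the branch points are generic.

The new idea in the proof of Theorem A is that these lower bounds already determine the asymptotics, without any analysis of the lost covers. If we let one simple branch point run into $x_r$, the resulting inequality says that the normalized count, as a function of $b$ and $C_r$, is superharmonic for a random walk on $\Gamma$. Such a function is asymptotically constant. The constant can be read off at the vertex $1\in\Gamma$, where the point $x_r$ is unramified and may be forgotten. This removes the points $x_i$ one at a time (cf.\ \S\,5).

What remains is the case $r=0$, which is treated in \S\,4 by combining known techniques. We spread the branch points along a chain or a cycle of rational curves, as in tropical Hurwitz theory (cf.\ \cite{CJM}, and \cite{CHT} for tropical degenerations in positive characteristic). We then use the fact, familiar from \cite{He}, \cite{We2} and \cite{BT}, that inseparable components carry exact differentials.

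Part of the argument applies to all curves.

\begin{intthm}[= Theorem \ref{limit} and Proposition \ref{values}]
For every $X$ there is a constant $c(X)\in(0,\infty]$, independent of $r$, the points $x_i$ and the classes $C_i$, such that
\[ \theta^{-b}\,H_b(X;C_1,\dots,C_r)\longrightarrow 2\,c(X)\prod_{i=1}^r w(C_i) \]
as $b\to\infty$ subject to $(*)$. We have $c(X)\leq1$ for every $X$ of genus $1$, and $c(X)\geq(n!\,N)^{g-1}$ for the generic curve of any genus $g$.
\end{intthm}

For $g\geq2$ this falls short of an asymptotic formula. We expect the last inequality to be an equality, but we have not proved even that $c(X)$ is finite in that case.

Because the convergence comes from a monotone quantity, we also obtain information when $b=0$.

\begin{intthm}[= Corollary \ref{ineq}]
For any $r\geq1$ distinct points of $\mbP^1$ and any $p$-regular classes $C_1,\dots,C_{r-1}$,
\[ \sum_{C}e(C)\,H_0(\mbP^1;C_1,\dots,C_{r-1},C)\leq\frac1{n!}\prod_{i=1}^{r-1}w(C_i), \]
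where $C$ runs over the $p$-regular classes.
\end{intthm}

For $p>n$ this is an equality, which reflects the freeness of the fundamental group of a punctured sphere. For $p=n=3$ it says that the $p$-rank of a hyperelliptic curve is at most its genus. For $r=3$ it constrains the numbers of tame Belyi maps of every degree. In \S\,6 we work out examples and compare Theorem A with the formula of \cite{Wa}.

\section{Preliminaries}

\subsection{}
We fix an odd prime $p$ and an integer $n\geq2$. Except in \S\,6.1, all fields have characteristic $p$. A \emph{class} is a $p$-regular conjugacy class of $S_n$, and $[\sigma]$ is the class of $\sigma$. Since $p$ is odd, the transpositions form a class $T$.

\subsection{}
Let $X$ be a proper smooth connected curve over an algebraically closed field $k$, with distinct marked points $s_1,\dots,s_m$. A \emph{cover of type} $(C_1,\dots,C_m)$ is a finite flat morphism $Y\to X$ of degree $n$, with $Y$ smooth but possibly disconnected, which is \'etale outside the $s_i$, and whose ramification indices over $s_i$ are the cycle lengths of $C_i$. Such a cover is tame. We put
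\[ H(X;C_1,\dots,C_m):=\sum_{Y/X}\frac{1}{|\mr{Aut}(Y/X)|}, \]
the sum being over isomorphism classes. The sum is finite, and it is unchanged by algebraically closed extensions of $k$ (cf.\ \cite{SGA1}, Exp.\,XIII). We write $\Hf$ for the contribution of the covers with monodromy group $S_n$.

Given $x_1,\dots,x_r\in X(k)$, let $k_b$ be an algebraic closure of $k(X^b)$, and let $z_1,\dots,z_b\in X(k_b)$ be the tautological points. Then
\[ H_b(X;C_1,\dots,C_r):=H(X_{k_b};C_1,\dots,C_r,T,\dots,T), \]
where the marked points are the $x_i$ and the $z_j$. We define $\Hf_b$ likewise. These numbers depend on the $x_i$, although the notation omits them. A point with trivial local monodromy may be forgotten:
\begin{equation}\label{forget}
H_b(X;C_1,\dots,C_{r-1},[1])=H_b(X;C_1,\dots,C_{r-1}),
\end{equation}
and similarly for $\Hf_b$.

\subsection{}
A curve, or a pointed curve, is \emph{generic} if it lies over the generic point of its moduli space over $\mbF_p$. Thus $\mbP^1$ is generic, and a curve of genus $1$ is generic when its $j$-invariant is transcendental. If $X$ is generic, so is $(X;z_1,\dots,z_b)$. The pointed curve $(\mbP^1;0,\infty,z_1,\dots,z_b)$ is also generic.

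Throughout, $R$ denotes a complete discrete valuation ring of characteristic $p$ with algebraically closed residue field, uniformizer $\pi$ and fraction field $K$. The stack $\overline{\mcM}_{g,m,\mbF_p}$ is irreducible. Hence every pointed stable curve is, after a field extension, the special fiber of a pointed stable curve over some $R$ whose geometric generic fiber is generic.

\subsection{}
Let $\omega=u\,dx$ be a rational differential on a smooth curve, where $x$ is a separating function, and put $\partial=d/dx$. By Cartier's criteria, $\omega$ is exact if and only if $\partial^{p-1}u=0$. It is \emph{logarithmic}, i.e., of the form $d\varphi/\varphi$ over the algebraic closure of the base field, if and only if
\begin{equation}\label{cartier}
\partial^{p-1}u=-u^p.
\end{equation}
Pull-backs of logarithmic differentials are logarithmic. An exact differential has zero residues, so it has no simple pole.

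\subsection{}
Let $U$ be either $\mathbb{G}_{m,K}$ or an elliptic curve over $K$ with multiplicative reduction. It has a N\'eron model $\mcN$, which is smooth and separated over $R$, and only locally of finite type in the first case (cf.\ \cite{BLR}, \S\,1.5 and \S\,10.1). If $\mathcal{Z}$ is smooth over $R$, every morphism $\mathcal{Z}_K\to U$ extends to $\mathcal{Z}\to\mcN$. The sheaf $\Omega_{\mcN/R}$ is generated by a logarithmic differential $\omega_0$, namely $dx/x$ or the canonical differential of the Tate curve.

\subsection{}
We use the Perron--Frobenius theorem in the following form (cf.\ \cite{Se}, Chap.\,1). The spectral radius $\theta$ of a finite connected bipartite graph with at least one edge is a simple eigenvalue, with a positive eigenfunction. The eigenvalue $-\theta$ is also simple, and all other eigenvalues have absolute value less than $\theta$. Every proper subgraph has spectral radius less than $\theta$.

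\section{The graph of $p$-regular permutations}

In this section, we collect the properties of $\Gamma=\Gamma_n$ that will be needed. Let $A$ be its adjacency matrix. The sign character makes $\Gamma$ bipartite.

\begin{lemma}
The graph $\Gamma$ is connected.
\end{lemma}
\begin{proof}
A $p$-regular permutation $\sigma\neq1$ has a cycle of length $m\geq2$. If $m\not\equiv1\pmod p$, multiply by a transposition which cuts it into cycles of lengths $1$ and $m-1$. Otherwise $m>p$, and we cut it into cycles of lengths $2$ and $m-2$. In both cases the new permutation is $p$-regular and has more cycles. Repeating this, we reach $1$.
\end{proof}

Thus $\theta$, $e$, $w$ and $N$ are well defined. Conjugation acts on $\Gamma$, so $e$ is a class function by uniqueness. The function $\sgn\cdot e$ has eigenvalue $-\theta$ and is therefore orthogonal to $e$. Write $\theta_a$ for the spectral radius of $\Gamma_a$, with $\theta_1=0$.

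\begin{lemma}\label{young}
If $0<a<n$, then $\theta_a+\theta_{n-a}<\theta$.
\end{lemma}
\begin{proof}
The $p$-regular elements of $S_a\times S_{n-a}$ span a proper subgraph of $\Gamma$. It is the Cartesian product of $\Gamma_a$ and $\Gamma_{n-a}$, whose spectral radius is $\theta_a+\theta_{n-a}$. Now apply \S\,1.6.
\end{proof}

Next, we pass from $A$ to a random walk by Doob's transform. Put
\[ Q(\sigma,\sigma'):=\frac{A(\sigma,\sigma')\,e(\sigma')}{\theta\,e(\sigma)},\qquad \nu(\sigma):=\frac{e(\sigma)^2}{N}. \]
Then $Q$ is an irreducible stochastic matrix with stationary distribution $\nu$. By the orthogonality just noted, the even vertices and the odd vertices each have $\nu$-mass $\frac12$. Diagonalizing $A$, we find that
\begin{equation}\label{mix}
Q^j(\sigma,\sigma')\longrightarrow2\,\nu(\sigma')\qquad\text{as $j\to\infty$ with $(-1)^j=\sgn(\sigma\sigma')$.}
\end{equation}

Let $q_j(\sigma)$ be the probability that the walk started at $\sigma$ first visits $1$ at time $j\geq0$. The chain is finite and irreducible, so there are constants $M_0$ and $0<\rho_0<1$ with
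\begin{equation}\label{hit}
\sum_{j\geq0}q_j(\sigma)=1,\qquad q_j(\sigma)\leq M_0\,\rho_0^{\,j}.
\end{equation}
From now on we fix $\rho<1$ larger than each of the following numbers:
\begin{itemize}
\item $\rho_0$;
\item $|\lambda|/\theta$, for every eigenvalue $\lambda\neq\pm\theta$ of $A$;
\item $(\theta_a+\theta_{n-a})/\theta$, for $0<a<n$.
\end{itemize}

\section{Admissible covers}

In this section, we recall how tame covers degenerate, and we derive the inequality on which \S\,5 is based. Let $\mcX$ be a proper semistable curve over $R$ with smooth, geometrically connected generic fiber, marked by disjoint sections of its smooth locus.

\begin{defi}
A cover of $\mcX_{\overline K}$, branched only at the marked points, has \emph{good degeneration} if, after a finite extension of $K$, the normalization of $\mcX$ in it is \'etale over the generic points of the special fiber.
\end{defi}

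By purity and Abhyankar's lemma, this normalization is then a tame admissible cover. We quote the standard description of such covers (cf.\ \cite{HM}, \S\,4; \cite{Mo}, \S\,3; \cite{Sa}; \cite{We1}).

\begin{prop}\label{glue}
The groupoid of covers of a given type with good degeneration is equivalent to the groupoid of the following data:
\begin{itemize}
\item[(a)] a tame cover of each normalized component $W$ of the special fiber, of the given type at the marked points, and otherwise branched only at the nodes;
\item[(b)] at each node, a bijection between the fibers at tangential base points on the two branches, carrying one local monodromy to the inverse of the other.
\end{itemize}
The monodromy group of the cover contains those of the covers in \textup{(a)}. In particular, the weighted number of covers with good degeneration is
\begin{equation}\label{gluing}
\sum_{(C_q)}\ \prod_{q}\frac{n!}{|C_q|}\ \prod_W H(W;\dots).
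\end{equation}
Here a class $C_q$ is chosen for each node $q$, and is imposed on both branches at $q$.
\end{prop}

Thus \eqref{gluing} is a lower bound for the number of all covers of $\mcX_{\overline K}$ of the given type. If the special fiber is smooth, this says that $H$ cannot increase under specialization.

\begin{lemma}\label{three}
For any classes $C$ and $C'$,
\[ H(\mbP^1;C,C',T)=\frac1{n!}\sum_{\sigma\in C,\ \sigma'\in C'}A(\sigma,\sigma'). \]
\end{lemma}
\begin{proof}
Place the marked points at $0,\infty,1$. The components of the cover which are unramified over $1$ are of the form $x\mapsto x^m$. Suppose that the remaining component has genus $\gamma$ and has $s\geq2$ points over $\{0,\infty\}$. The Riemann--Hurwitz formula gives $2\gamma-2+s=1$, so $\gamma=0$ and $s=3$.

Up to exchanging $0$ and $\infty$, this component is therefore $x\mapsto\kappa\,x^{a}(x-1)^{a'}$, where $a$, $a'$ and $a+a'$ are prime to $p$. Conversely, such a map has exactly one further ramification point, $x=a/(a+a')$, which is simple. The constant $\kappa$ is fixed by requiring its image to be $1$. The automorphism group has order $2$ if $a=a'$, and is trivial otherwise.

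So the covers of type $(C,C',T)$ and their automorphism groups are the same as in characteristic zero. There the assertion follows from the Riemann existence theorem.
\end{proof}

Now let $X$ be any curve, let $r\geq1$, and fix $x_1,\dots,x_r$ and $C_1,\dots,C_{r-1}$. For $\sigma\in\Gamma$ put
\begin{equation}\label{defG}
G_b(\sigma):=\frac{H_b(X;C_1,\dots,C_{r-1},[\sigma])}{\theta^{\,b}\,w(C_1)\cdots w(C_{r-1})\,w([\sigma])}.
\end{equation}

\begin{prop}\label{super}
We have $G_{b+1}\geq QG_b$ at every vertex of $\Gamma$. The same holds if $H_b$ is replaced by $\Hf_b$ in \eqref{defG}.
\end{prop}
\begin{proof}
Let $t$ be a local parameter at $x_r$, and let $R=k_b[[t]]$ be the completed local ring of $X_{k_b}$ at this point. The tautological point $z_{b+1}\in X(R)$ is generic over $k_b$ and specializes to $x_r$. Blow up $X_R$ at the point where these two sections meet. The new special fiber consists of $X_{k_b}$ and a projective line attached to it at $x_r$. This line carries the sections $x_r$ and $z_{b+1}$.

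Write $h_b(\sigma):=H_b(X;C_1,\dots,C_{r-1},[\sigma])/|[\sigma]|$. Proposition \ref{glue} and Lemma \ref{three} give
\[ |[\sigma]|\cdot h_{b+1}(\sigma)\ \geq\ \sum_{C'}n!\,h_b(C')\,H(\mbP^1;C',[\sigma],T)\ =\ |[\sigma]|\cdot(Ah_b)(\sigma). \]
Up to a constant factor, $G_b=h_b/(\theta^be)$. Hence $h_{b+1}\geq Ah_b$ is the required inequality. If the cover of the component $X_{k_b}$ has monodromy group $S_n$, then so does the glued cover. This proves the last assertion.
\end{proof}

\section{Logarithmic differentials}

In this section, we treat the case $r=0$ for $g\leq1$. Let $b\geq2$, and let $\mcX/R$ be a pointed stable curve with smooth generic fiber $X$, of one of the following two kinds.
\begin{itemize}
\item[(0)] $X=\mbP^1$, marked by $D=\{0,\infty\}$ and $z_1,\dots,z_b$. The special fiber is a chain of $b$ projective lines joining $0$ to $\infty$.
\item[(1)] $X$ has genus $1$, is marked by $z_1,\dots,z_b$, and $D=\emptyset$. The special fiber is a cycle of $b$ projective lines.
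\end{itemize}
In both cases each line contains exactly one $z_j$. The curve $U=X\setminus D$ is as in \S\,1.5, with origin $z_1$ in case (1). The smooth locus of $\mcX\setminus D$ is open in the N\'eron model $\mcN$. Hence the $z_j$ specialize to \emph{distinct} connected components of the special fiber of $\mcN$. These statements remain true after any finite extension of $K$.

\begin{lemma}\label{max}
Let $f\colon Y\to X_{\overline K}$ be a cover which is tame over $D$, simply branched over the $z_j$, and \'etale elsewhere. Then $f$ has good degeneration.
\end{lemma}
\begin{proof}
We treat one connected component at a time, and call it $Y$. Let $E$ be the reduced inverse image of $D$. Let $y_j$ be the ramification point over $z_j$, for those $j$ for which it lies on $Y$. The differential $\omega:=f^*\omega_0$ is logarithmic, and its divisor is $\sum y_j-E$.

First, we choose a model. After a finite extension of $K$, there is a regular semistable model $\mcY'$ of $Y$ dominating $\mcX$, on which the points of $E$ and the $y_j$ extend to disjoint sections (cf.\ \cite{L}). Consider a smooth rational component which meets the rest of the special fiber in one point and does not meet $E$. It is a $(-1)$-curve, and contracts to a smooth point outside $E$. Contract such components until none is left, and call the result $\mcY$. This is a regular semistable model, and the $y_j$ are sections of
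\[ \mcY^\circ:=\mcY^{\mr{smooth}}\setminus E. \]
By the N\'eron property, $f$ extends to a morphism $\mcY^\circ\to\mcN$. This has two consequences.
\begin{itemize}
\item[(i)] Each irreducible component $W$ of the special fiber of $\mcY$ meets at most one $y_j$. Indeed, $W\cap\mcY^\circ$ is connected, whereas the $z_j$ lie in distinct components of $\mcN$.
\item[(ii)] No component of the special fiber of $\mcY'$ which dominates a component of that of $\mcX$ is contracted in $\mcY$. Indeed, a contracted component maps to a closed point of $\mcY^\circ$, and hence to a closed point of $\mcN$.
\end{itemize}

Next, let $v(W)$ be the order of $\omega$ along $W$, and let $\omega_W\neq0$ be the restriction of $\pi^{-v(W)}\omega$ to the normalization of $W$. At the generic point of $W$, write $\omega=\pi^{v(W)}u\,dx$, where $x$ is an \'etale coordinate and $u$ is a unit. By \eqref{cartier},
\[ \partial^{p-1}u=-\pi^{(p-1)v(W)}u^p. \]
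The left-hand side is integral. Therefore $v(W)\geq0$, and $\omega_W$ is \emph{exact} whenever $v(W)>0$.

The form $\omega_W$ has simple poles where $W$ meets $E$, and a simple zero where it meets a $y_j$. Its other zeros and poles lie at the nodes. At a node $st=\pi$ with branches $W=\{s=0\}$ and $W'=\{t=0\}$, where possibly $W=W'$, the form $\omega$ is a unit times $s^{v(W)}t^{v(W')}\,dt/t$. So the order of $\omega_W$ at this point is
\[ v(W')-v(W)-1. \]

We claim that $v$ vanishes identically. Suppose not, and choose $W$ with $v(W)>0$ maximal. Then $\omega_W$ has no simple pole. It follows that $W$ does not meet $E$, and that $\omega_W$ has order at most $-2$ at each of the $d$ points lying over nodes. If $\gamma$ is the geometric genus of $W$, then (i) gives
\[ 2\gamma-2=\deg\omega_W\leq1-2d. \]
Thus $d\leq1$. If $d=1$, then $\gamma=0$, and $W$ would have been contracted. If $d=0$, then $W$ is the whole special fiber, so $Y$ has good reduction and $E=\emptyset$. We are then in case (1), and $X$ is a quotient of the Jacobian of $Y$. This is impossible, because $X$ has multiplicative reduction. The claim follows.

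Finally, let $W$ be a component of the special fiber of $\mcY'$ which dominates a component of that of $\mcX$. By (ii) and the claim, $f^*\omega_0$ generates $\Omega_{\mcY'/R}$ at the generic point of $W$. Hence $\mcY'\to\mcX$ is \'etale there, as required.
\end{proof}

\begin{prop}\label{anchor}
We have $H_b(\mbP^1)=A^b(1,1)/n!$ for all $b\geq0$. If $X$ is generic of genus $1$ and $b\geq2$, then $H_b(X)$ is the trace of $A^b$ on the class functions on $\Gamma$. In both cases,
\begin{equation}\label{base}
H_b(X)=2\,(n!\,N)^{g-1}\,\theta^{\,b}\,\bigl(1+O(\rho^b)\bigr)\qquad\text{for even $b$.}
\end{equation}
\end{prop}
\begin{proof}
The first formula is clear for $b\leq1$. For $b\geq2$, use \S\,1.3 to choose a family of kind (0) or (1) whose geometric generic fiber is generic. In case (0), impose the trivial class at $0$ and $\infty$. By Lemma \ref{max}, the sum \eqref{gluing} counts all covers. By Lemma \ref{three}, the numbers $\frac{n!}{|C|}H(\mbP^1;C,C',T)$ are the entries of the matrix of $A$ on class functions. Multiplying these matrices along the chain or the cycle gives the two formulas.

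The unit eigenfunctions of $A$ for $\pm\theta$ are the class functions $e/\sqrt N$ and $\sgn\cdot e/\sqrt N$. Together with the choice of $\rho$, this gives \eqref{base}.
\end{proof}

\section{Computation via the Perron--Frobenius theorem}

We now return to arbitrary ramification. The argument of \S\,4 is no longer available, because a single fiber may contain many zeros of $\omega$. Instead, we combine Proposition \ref{super} with the following lemma.

\begin{lemma}\label{markov}
Fix $\epsilon=\pm1$, and call a pair $(b,\sigma)$ \emph{allowed} if $\sgn(\sigma)=\epsilon(-1)^b$. Let $G_b\colon\Gamma\to[0,\infty)$, for $b\geq0$, be functions which vanish outside the allowed pairs and satisfy $G_{b+1}\geq QG_b$.
\begin{itemize}
\item[(i)] The numbers $m_b:=\sum_\sigma\nu(\sigma)G_b(\sigma)$ are nondecreasing. If $m\in[0,\infty]$ is their limit, then $G_b(\sigma)\to2m$ along allowed pairs, for every $\sigma$.
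\item[(ii)] Suppose that $m<\infty$, and that $|G_b(1)-2m|\leq M\rho^b$ whenever $(b,1)$ is allowed. Then $|G_b(\sigma)-2m|\leq M'\rho^b$ for all allowed pairs, where $M'$ depends only on $n$, $p$, $m$ and $M$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Since $\nu Q=\nu$, we have $m_{b+1}\geq m_b$. For fixed $a$, we have $G_b\geq Q^{b-a}G_a$. By \eqref{mix}, the right-hand side tends to $2m_a$ along allowed pairs. Letting $a\to\infty$, we obtain
\[ \liminf G_b(\sigma)\geq2m\qquad\text{for every $\sigma$.} \]
This settles the case $m=\infty$. Suppose that $m<\infty$. For each $b$, the allowed vertices have $\nu$-mass $\frac12$, so
\begin{equation}\label{mean}
\sum_{\sigma:\ (b,\sigma)\text{ allowed}}\nu(\sigma)\bigl(G_b(\sigma)-2m\bigr)=m_b-m\leq0.
\end{equation}
Each term of this finite sum has nonnegative lower limit. Hence each term tends to $0$.

(ii) We first observe that
\[ G_b(\sigma)\geq\sum_{j=0}^{b}q_j(\sigma)\,G_{b-j}(1). \]
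This is clear if $\sigma=1$ or $b=0$. The general case follows by induction on $b$, because $q_0(\sigma)=0$ and $q_{j+1}(\sigma)=(Qq_j)(\sigma)$ for $\sigma\neq1$.

If $(b,\sigma)$ is allowed and $q_j(\sigma)\neq0$, then $(b-j,1)$ is allowed. So \eqref{hit} gives
\[ G_b(\sigma)-2m\ \geq\ -2mM_0\sum_{j>b}\rho_0^{\,j}-MM_0\,\rho^b\sum_{j\geq0}(\rho_0/\rho)^j\ \geq\ -M''\rho^b, \]
where $M''$ depends only on $n$, $p$, $m$ and $M$. Inserting this bound into all terms of \eqref{mean} but one, we get $\nu(\sigma)(G_b(\sigma)-2m)\leq M''\rho^b$. This proves (ii).
\end{proof}

\begin{thm}\label{limit}
Let $X$ be any proper smooth connected curve. There is a constant $c(X)\in(0,\infty]$ such that, for all $r\geq0$, all distinct points $x_1,\dots,x_r$ and all classes $C_1,\dots,C_r$,
\begin{equation}\label{lim}
\theta^{-b}\,H_b(X;C_1,\dots,C_r)\longrightarrow2\,c(X)\prod_{i=1}^rw(C_i)
\end{equation}
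as $b\to\infty$ subject to $(*)$. Moreover, for $r\geq1$ and every $b\geq0$,
\begin{equation}\label{upper}
\sum_Ce(C)\,H_b(X;C_1,\dots,C_{r-1},C)\leq N\,c(X)\,\theta^{\,b}\prod_{i=1}^{r-1}w(C_i).
\end{equation}
\end{thm}
\begin{proof}
By Proposition \ref{super}, Lemma \ref{markov} applies to the functions \eqref{defG}, with $\epsilon=\sgn(C_1)\cdots\sgn(C_{r-1})$.

First take $r=1$, with any point $x_1$. By \eqref{forget}, we have $G_b(1)=\theta^{-b}H_b(X)$. Thus $\theta^{-b}H_b(X)$ has a limit along even $b$, which we call $2c(X)$. The trivial cover shows that $c(X)\geq m_0>0$. This proves \eqref{lim} for $r=0$.

Now let $r\geq1$, and assume \eqref{lim} for $r-1$. By \eqref{forget}, this assumption says that $G_b(1)\to2c(X)$. Hence $m=c(X)$ in Lemma \ref{markov}\,(i), and $G_b(\sigma)\to2c(X)$ for every $\sigma$. This is \eqref{lim} for $r$.

Finally, $\nu(C)=e(C)w(C)/N$ for each class $C$. So \eqref{upper} is the inequality $m_b\leq m$.
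\end{proof}

\begin{thm}\label{main}
Let $X$ be generic of genus $g\leq1$. For all distinct points $x_1,\dots,x_r$, all classes $C_1,\dots,C_r$ and all $b$ satisfying $(*)$, both $H_b(X;C_1,\dots,C_r)$ and $\Hf_b(X;C_1,\dots,C_r)$ are equal to
\[ 2\,(n!\,N)^{g-1}\cdot\theta^{\,b}\cdot\prod_{i=1}^rw(C_i)\cdot\bigl(1+O(\rho^b)\bigr), \]
with an implied constant depending only on $(n,p,r)$.
\end{thm}
\begin{proof}
Both $H_b$ and $\Hf_b$ satisfy \eqref{forget} and Proposition \ref{super}. So, for either of them, Lemma \ref{markov} deduces the assertion for $r$ from the assertion for $r-1$, with a constant independent of the points. It therefore suffices to treat $r=0$. For $H_b$ this is \eqref{base}, and it remains to consider $\Hf_b$.

Suppose first that $g=0$. The monodromy group is generated by transpositions, so it is $S_n$ as soon as the cover is connected. A disconnected cover is a union of covers of degrees $a$ and $n-a$, which share out the $b$ branch points between them. By Proposition \ref{anchor}, the weighted number of covers of degree $a$ with $j$ generic simple branch points is at most $\theta_a^{\,j}$ (for $a=1$, read $0^0=1$). Consequently,
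\[ H_b(\mbP^1)-\Hf_b(\mbP^1)\leq\sum_{a=1}^{n-1}\sum_{j=0}^b\binom bj\theta_a^{\,j}\,\theta_{n-a}^{\,b-j}=\sum_{a=1}^{n-1}(\theta_a+\theta_{n-a})^b. \]
This is $O(\rho^b\theta^b)$ by the choice of $\rho$. The theorem is now proved for $g=0$ and all $r$.

Next, let $X$ be generic of any genus $g\geq1$, and let $b\geq2$ be even. By \S\,1.3, the pointed curve $(X;z_1,\dots,z_b)$ degenerates to a projective line with $g$ fixed pairs of points identified and $b$ generic marked points. Proposition \ref{glue} and the genus $0$ case give
\begin{equation}\label{lower}
\begin{split}
\Hf_b(X)&\geq\sum_{C_1,\dots,C_g}\ \prod_{i=1}^g\frac{n!}{|C_i|}\cdot\Hf_b(\mbP^1;C_1,C_1,\dots,C_g,C_g)\\
&=\frac{2\,\theta^{\,b}}{n!\,N}\Bigl(\sum_C\frac{n!\,w(C)^2}{|C|}\Bigr)^{g}\bigl(1+O(\rho^b)\bigr)\\
&=2\,(n!\,N)^{g-1}\,\theta^{\,b}\,\bigl(1+O(\rho^b)\bigr).
\end{split}
\end{equation}
For $g=1$, the opposite inequality follows from $\Hf_b\leq H_b$ and \eqref{base}. This completes the proof.
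\end{proof}

\begin{prop}\label{values}
If $X$ is generic of genus $g$, then $c(X)\geq(n!\,N)^{g-1}$, with equality for $g\leq1$. If $X$ is any curve of genus $1$, then $c(X)\leq1$.
\end{prop}
\begin{proof}
The first assertion follows from \eqref{base} and \eqref{lower}. The second holds because $H$ cannot increase under specialization.
\end{proof}

\begin{cor}\label{ineq}
For any $r\geq1$ distinct points of $\mbP^1$ and any classes $C_1,\dots,C_{r-1}$,
\[ \sum_Ce(C)\,H_0(\mbP^1;C_1,\dots,C_{r-1},C)\leq\frac1{n!}\prod_{i=1}^{r-1}w(C_i). \]
\end{cor}
\begin{proof}
Take $b=0$ and $c(\mbP^1)=1/(n!\,N)$ in \eqref{upper}.
\end{proof}

\section{Relation with other results}

\subsection{}
In characteristic zero, $\Gamma$ is replaced by the whole Cayley graph of $S_n$. Its adjacency operator $\widetilde A$ acts on class functions as the cut-and-join operator (cf.\ \cite{GJ}), and its eigenfunctions there are the irreducible characters. Proposition \ref{anchor} is the counterpart of the classical formulas for simply branched covers in genus $0$ and $1$ (cf.\ \cite{D}).

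The trivial and sign characters give the leading term
\[ 2\,(n!)^{2g-2}\binom n2^{b}\prod_{i=1}^r|C_i| \]
of Frobenius' formula. Let $X$ be as in Theorem A, and lift it, together with its branch points, to characteristic zero. Tame covers lift uniquely. So the weighted proportion of covers of the lifted curve which have good reduction is asymptotic to
\[ \Bigl(\frac N{n!}\Bigr)^{g-1}\cdot\Bigl(\theta\Big/\binom n2\Bigr)^{b}\cdot\prod_{i=1}^re(C_i). \]
Each fixed branch point thus contributes an independent local factor $e(C_i)$. For $n\geq p$, we have $\theta<\binom n2$ by \S\,1.6, so the proportion decays exponentially.

\subsection{}
For $n=p$, the constants can be written down. Let $\chi_j$ be the character of the hook $(p-j,1^j)$, where $0\leq j\leq p-1$. Its eigenvalue under $\widetilde A$ is $c_j=p(p-1-2j)/2$. The character $\chi_j$ takes the value $(-1)^j$ on $p$-cycles, and $\sum_j(-1)^j\chi_j$ vanishes on all other elements.

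Let $\lambda$ be one of the $p-1$ roots of the equation
\[ \sum_{j=0}^{p-1}\frac1{\lambda-c_j}=0,\qquad\text{and put}\qquad u_\lambda:=\sum_{j=0}^{p-1}\frac{(-1)^j\chi_j}{\lambda-c_j}. \]
Then $u_\lambda$ vanishes on $p$-cycles, while $(\lambda-\widetilde A)u_\lambda$ vanishes everywhere else. Hence $Au_\lambda=\lambda u_\lambda$. Together with the non-hook characters, whose eigenvalues are less than $c_1$, the $u_\lambda$ form a basis of the class functions on $\Gamma$. The largest root lies between $c_1$ and $c_0$. It is therefore $\theta$, and $e=u_\theta/u_\theta(1)$. For example,
\[ \theta=\sqrt3\quad(p=3),\qquad\theta=\sqrt{\frac{75+5\sqrt{145}}2}=8.22\ldots\quad(p=5). \]
The corresponding growth rates in characteristic zero are $3$ and $10$.

\subsection{}
Let $n=p=3$, so that $e(T)=1/\sqrt3$ and $w(T)=\sqrt3$. Take $r=2\gamma+2$ points of $\mbP^1$, and let $f$ be the $3$-rank of the hyperelliptic curve of genus $\gamma$ branched at them. Covers of type $(T,\dots,T)$ arise from \'etale $\mathbb{Z}/3$-torsors on this curve, and
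\[ H_0(\mbP^1;T,\dots,T)=3^{f}/2. \]
Corollary \ref{ineq} then reads $f\leq\gamma$, with equality exactly when the curve is ordinary. For general $n$ and $p$, equality in Corollary \ref{ineq} may therefore be regarded as an ordinariness condition on the pointed line.

\subsection{}
Finally, the formula of \cite{Wa} is built from constants of the same kind. Consider the path with vertices $1,\dots,p-1$. Its eigenfunctions, normalized to be $1$ at the first vertex, are
\[ e_j(a)=\frac{\sin(\pi aj/p)}{\sin(\pi j/p)},\qquad\text{with}\qquad N_j:=\sum_ae_j(a)^2=\frac p{2\sin^2(\pi j/p)}. \]
Theorem A of \cite{Wa} states that, for $p>2(g-1)$, a general curve of genus $g\geq2$ carries $2^{-g}\sum_{j=1}^{p-1}N_j^{\,g-1}$ dormant indigenous bundles. In both problems, a graph from characteristic zero is cut off where $p$ intervenes, and each handle contributes, up to a fixed factor, the squared norm of an eigenfunction. For dormant indigenous bundles, all eigenfunctions appear and the formula is exact. For covers with arbitrary ramification, an exact formula would have to depend on the position of the branch points, as \S\,6.3 shows, whereas the leading term in Theorem \ref{main} does not.

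\begin{thebibliography}{99}

\bibitem{BLR} S. Bosch, W. L\"utkebohmert, M. Raynaud, \textit{N\'eron models}, Springer, 1990.

\bibitem{B} I. Bouw, \textit{Construction of covers in positive characteristic via degeneration}, Proc. Amer. Math. Soc. \textbf{137} (2009); arXiv:0709.2036.

\bibitem{BO} I. Bouw, B. Osserman, \textit{Some $4$-point Hurwitz numbers in positive characteristic}, Trans. Amer. Math. Soc. \textbf{363} (2011); arXiv:0906.1793.

\bibitem{BZ} I. Bouw, L. Zapponi, \textit{Existence of covers with fixed ramification in positive characteristic}, arXiv:1206.1262.

\bibitem{BT} U. Brezner, M. Temkin, \textit{Lifting problem for minimally wild covers of Berkovich curves}, J. Algebraic Geom. \textbf{29} (2020).

\bibitem{CJM} R. Cavalieri, P. Johnson, H. Markwig, \textit{Tropical Hurwitz numbers}, J. Algebraic Combin. \textbf{32} (2010).

\bibitem{CHT} K. Christ, X. He, I. Tyomkin, \textit{On the Severi problem in arbitrary characteristic}, Publ. Math. IH\'ES \textbf{137} (2023).

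\bibitem{D} R. Dijkgraaf, \textit{Mirror symmetry and elliptic curves}, in: The moduli space of curves, Progr. Math. \textbf{129}, Birkh\"auser, 1995.

\bibitem{GJ} I. Goulden, D. Jackson, \textit{Transitive factorisations into transpositions and holomorphic mappings on the sphere}, Proc. Amer. Math. Soc. \textbf{125} (1997).

\bibitem{SGA1} A. Grothendieck, \textit{Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. \textbf{224}, Springer, 1971.

\bibitem{HM} J. Harris, D. Mumford, \textit{On the Kodaira dimension of the moduli space of curves}, Invent. Math. \textbf{67} (1982).

\bibitem{He} Y. Henrio, \textit{Arbres de Hurwitz et automorphismes d'ordre $p$ des disques et des couronnes $p$-adiques formels}, arXiv:math/0011098.

\bibitem{Hi} M. Hippold, \textit{Logarithmic Hurwitz spaces in mixed and positive characteristic with wild ramification}, arXiv:2602.16434.

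\bibitem{L} Q. Liu, \textit{Stable reduction of finite covers of curves}, Compos. Math. \textbf{142} (2006).

\bibitem{Mo} S. Mochizuki, \textit{The geometry of the compactification of the Hurwitz scheme}, Publ. Res. Inst. Math. Sci. \textbf{31} (1995).

\bibitem{O1} B. Osserman, \textit{Rational functions with given ramification in characteristic $p$}, Compos. Math. \textbf{142} (2006).

\bibitem{O2} B. Osserman, \textit{Linear series and the existence of branched covers}, Compos. Math. \textbf{144} (2008).

\bibitem{R} M. Raynaud, \textit{Sp\'ecialisation des rev\^etements en caract\'eristique $p>0$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{32} (1999).

\bibitem{Sa} M. Sa\"{\i}di, \textit{Rev\^etements mod\'er\'es et groupe fondamental de graphe de groupes}, Compos. Math. \textbf{107} (1997).

\bibitem{Se} E. Seneta, \textit{Non-negative matrices and Markov chains}, 2nd ed., Springer, 1981.

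\bibitem{T} A. Tamagawa, \textit{Finiteness of isomorphism classes of curves in positive characteristic with prescribed fundamental groups}, J. Algebraic Geom. \textbf{13} (2004).

\bibitem{Wa} Y. Wakabayashi, \textit{An explicit formula for the generic number of dormant indigenous bundles}, Publ. Res. Inst. Math. Sci. \textbf{50} (2014).

\bibitem{We1} S. Wewers, \textit{Deformation of tame admissible covers of curves}, in: Aspects of Galois theory, London Math. Soc. Lecture Note Ser. \textbf{256}, 1999.

\bibitem{We2} S. Wewers, \textit{Three point covers with bad reduction}, J. Amer. Math. Soc. \textbf{16} (2003).

\end{thebibliography}

\end{document}
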